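\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hmargin=3.3cm,vmargin=3.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\rel}{\mathrm{rel}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Optimal slopes for uniform twisted homological stability}
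\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the best slope with which the homology of mapping class groups, automorphism groups of free groups, and braid groups stabilises simultaneously for all irreducible algebraic coefficients. The slopes are $\frac13$, $\frac13$ and $\frac14$, as predicted by Miller--Patzt--Petersen--Randal-Williams, who obtained $\frac14$, $\frac14$ and $\frac1{34}$. The braid group case proves a conjecture of Bergstr\"om--Diaconu--Petersen--Westerland, and yields the expected asymptotics of the $r$th moment of quadratic $L$-functions over $\mathbb F_q(t)$ for all odd $q>4^{4(r+1)}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Three cases of the main theorem}

Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW} discovered that several families of groups have homological stability, with coefficients in irreducible algebraic representations, in a range which is the same for all representations. For mapping class groups, automorphism groups of free groups, and braid groups, their uniform ranges have slopes $\frac14$, $\frac14$ and $\frac1{34}$. They observed that these slopes cannot exceed $\frac13$, $\frac13$ and $\frac14$, and predicted that the upper bounds are the true values \cite[\S1.6]{MPPRW}. We prove all three predictions. They follow from one abstract result, Theorem \ref{thm:general}.

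All homology is rational. For a partition $\lambda$ we write $|\lambda|$ for its size, $l(\lambda)$ for its length, $\lambda'$ for its conjugate, and $S^\lambda$ for its Schur functor.

\subsubsection{Mapping class groups}
Let $V_\lambda(2g)$ be the space of traceless tensors in $S^\lambda(\Q^{2g})$. It is the irreducible representation of $\Sp_{2g}$ of highest weight $\lambda$ if $l(\lambda)\le g$, and is zero otherwise. The mapping class group $\Mod_g^1$ of a genus $g$ surface with one boundary component acts on it through $\Sp_{2g}(\Z)$.

\begin{thm}\label{thm:mod}
For every $\lambda$,
\[H_d(\Mod_g^1,\Mod_{g-1}^1;V_\lambda(2g),V_\lambda(2g-2))=0\qquad\text{for } d<\tfrac13(g-4).\]
The map from $H_d(\Mod_g^1;V_\lambda(2g))$ to the stable homology is an isomorphism for $g\ge 3d+6$.
\end{thm}

The range in \cite[Theorem 1.1]{MPPRW} is $d<\frac12(g-\frac12l(\lambda))$. It remains better for short partitions, but uniformly in $\lambda$ it gives $d<\frac14g$. Slope $\frac14$ is also that of the recent description of the cohomology of Torelli groups in \cite[\S1.3]{Gai}.

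\subsubsection{Automorphism groups of free groups}
Put $W=H_1(F_n;\Q)$, and let $W_{\lambda\mu}(n)$ be the space of traceless tensors in $S^\lambda(W)\otimes S^\mu(W^*)$. It is an irreducible representation of $\GL_n$ if $l(\lambda)+l(\mu)\le n$, and is zero otherwise. Twisting by an even power of the determinant changes $(\lambda,\mu)$ but not the action of $\Aut(F_n)$, so a uniform statement has to select a twist.

\begin{thm}\label{thm:aut}
If $\max(l(\lambda),\mu_2')<\frac12n$, then
\[H_d(\Aut(F_n),\Aut(F_{n-1});W_{\lambda\mu}(n),W_{\lambda\mu}(n-1))=0\qquad\text{for }d<\tfrac13(n-4).\]
Every irreducible algebraic representation $V$ of $\GL_n$ is isomorphic over $\GL_n(\Z)$ to some $W_{\lambda\mu}(n)$ with $\max(l(\lambda),\mu_2')\le\frac12n$. For such a choice,
\[H_d(\Aut(F_n);V)\longrightarrow H_d(\Aut(F_\infty);W_{\lambda\mu})\]
is an isomorphism for $n\ge3d+6$.
\end{thm}

The corresponding statement with slope $\frac14$ follows from \cite[Theorem 1.2]{MPPRW}. Our choice of twist is asymmetric in $\lambda$ and $\mu$; Remark \ref{rem:twist} explains why.

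\subsubsection{Braid groups}
The integral Burau representation maps the braid group $\beta_n$ to the even or odd symplectic group $\Sp_{n-1}$. Let $V_\lambda(n-1)$ be the space of traceless tensors in $S^\lambda$ of the reduced Burau representation. It is nonzero only if $n\ge2l(\lambda)$.

\begin{thm}\label{thm:braid}
For every $\lambda$,
\[H_d(\beta_n,\beta_{n-1};V_\lambda(n-1),V_\lambda(n-2))=0\qquad\text{for }d<\tfrac14(n-2).\]
The map from $H_d(\beta_n;V_\lambda(n-1))$ to the stable homology is an isomorphism for $n\ge4d+4$.
\end{thm}

For every $\lambda$ this contains the range $d<\frac1{17}(n-\max(2,l(\lambda)))$ of \cite[Theorem 1.4]{MPPRW}.

\subsection{Application to moments of quadratic \texorpdfstring{$L$}{L}-functions}

Bergstr\"om, Diaconu, Petersen and Westerland \cite[\S1.1]{BDPW} call $\theta$ a \emph{uniform stability bound} if $H_d(\beta_n;V_\lambda(n-1))\to H_d(\beta_{n+1};V_\lambda(n))$ is an isomorphism for all $\lambda$ and all $d\le\theta(n)$. They conjecture that there is one of the form $\frac14n-c$. By Theorem \ref{thm:braid} this holds with $c=1$. They also prove the following formula for any uniform stability bound, with error term $O(4^{g(r+1)}q^{-\theta(2g+1)/2})$. Substituting our bound gives:

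\begin{cor}\label{cor:moments}
Let $q$ be an odd prime power and $r\ge1$, and let $Q_r$ be the polynomial of degree $r(r+1)/2$ predicted by the recipe of \cite{CFKRS}. Then
\[q^{-2g-1}\sum_{\substack{f\in\mathbb F_q[t]\text{ monic, squarefree}\\ \deg f=2g+1}}L(\tfrac12,\chi_f)^r=Q_r(2g+1)+O\big(4^{g(r+1)}q^{-(2g-3)/8}\big).\]
\end{cor}

The error term saves a power when $q>4^{4(r+1)}$. The previous threshold was $q>4^{34(r+1)}$.

\subsection{The main theorem}

The induction in \cite{MPPRW} controls relative homology in degree $d$ by relative homology in degrees $j<d$, with coefficients in \emph{shifts} of the given coefficient system. Branching rules build these shifts from coefficient systems $U$ of the original kind, truncated below some rank $m$. At the point of truncation the relative homology is the absolute group $H_j(\Gamma_m;U(m))$. Staying clear of the truncations halves the uniform slope.

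We keep this framework, but show that the absolute groups vanish. The truncations that occur involve only long partitions, and for these the known \emph{stable} homology is zero in low degrees. It therefore suffices to know that $H_j(\Gamma_m;U(m))$ injects into the stable homology. For $j=d-1$ this looks circular, since injectivity in degree $d-1$ is normally deduced from vanishing of relative homology in degree $d$. We avoid the circularity by proving injectivity separately: at a stage when the relative group may still be nonzero, its connecting homomorphism already vanishes.

The argument needs a connectivity estimate of slope $\frac23$. For $\Mod_g^1$ and $\Aut(F_n)$ one is given in \cite{MPPRW}. For braid groups the estimate there, which compares $\beta_n$ with its arithmetic image, has slope $\frac18$. In Section \ref{sec:burau} we compare $\beta_n$ with the \emph{algebraic} group $\Sp_{n-1}$ instead. Slope $\frac23$ then follows from the Koszul property of a ring of coinvariants, which we prove by degenerating the logarithms of the Burau matrices to Chevalley generators of $\mathfrak{gl}_n$.

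\subsection{Sharpness}\label{sec:sharp}

If a coefficient system vanishes in ranks below $n_0$ and has nonzero stable homology in degree $d$, then its relative homology in degree $d$ is nonzero in some rank $n\ge n_0$. As noted in \cite[\S1.6]{MPPRW}, the stable homology in degree $d\ge1$ is nonzero, in the three respective cases, for
\[V_{(1^{3d})},\qquad W_{(1^d),(1^{2d})},\qquad V_{(d+1,2^d,1^{d-1})}.\]
(The middle example is written there in dual form.) Here $n_0$ equals $3d$, $3d$ and $4d$. Hence the last rank in which some relative $H_d$ is nonzero lies in $[3d,3d+4]$ in the settings of Theorems \ref{thm:mod} and \ref{thm:aut}, and in $[4d,4d+2]$ in that of Theorem \ref{thm:braid}. All three slopes are therefore optimal.

The constant $2$ in Theorem \ref{thm:braid} is forced by $H_0(\beta_2,\beta_1;V_{(1)}(1),V_{(1)}(0))=\Q$. Beyond this we do not locate the thresholds within the above intervals. We do not treat handlebody groups, the fourth family of \cite{MPPRW}, and we do not claim that the error term in Corollary \ref{cor:moments} is optimal.

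\subsection{Relation to earlier work}

The cell filtrations, the use of shifts, and the branching filtrations all come from \cite{MPPRW}. The stable homology is due to Looijenga and Kawazumi \cite{Loo,Kaw}, to Lindell \cite{Lin}, and to \cite{BDPW}. Theorem \ref{thm:conn} is modelled on \cite[Proposition 2.11]{MPPRW}, which rests on \cite[Theorem A.1]{RW}. Its proof uses the Koszul-like complex of Ellenberg--Venkatesh--Westerland \cite{EVW}, the relation of that complex to quantum shuffle algebras and quadratic covers of Nichols algebras found by Ellenberg--Tran--Westerland \cite{ETW}, and the freeness arguments of Milnor--Moore \cite[\S4]{MM}. The multiplicity one statement inside Proposition \ref{prop:koszul} goes back to the models of Gelfand--Zelevinsky \cite{GZ}. In a different direction, Ma \cite{Ma} approximates the optimal slope for a fixed braided vector space by finite computations, and also feeds knowledge of stable homology back into a stable range.

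\section{A general theorem for deducing stable ranges from stable homology}\label{sec:general}

\subsection{Formulation}

Let $\coprod_{n\ge0}\Gamma_n$ be a strict monoidal groupoid with objects $\N$. We use coefficient systems of $\Q$-vector spaces in the sense of \cite[\S2.1.2]{MPPRW}. Such a system $V$ has $\Gamma_n$-modules $V(n)$ and stabilisation maps $V(n-1)\to V(n)$, which add an object on the left. The shift $\Sigma V(n)=V(n+1)$ adds an object on the right. The truncation $\tau_{\ge e}V$ agrees with $V$ in ranks $n\ge e$ and is zero in lower ranks. We abbreviate
\[H_d(n;V)=H_d(\Gamma_n;V(n)),\qquad H_d^\rel(n;V)=H_d(\Gamma_n,\Gamma_{n-1};V(n),V(n-1)),\]
with all homology in negative rank taken to be zero. We write $H_d(\infty;V)$ for the colimit over $n$, and $\partial\colon H^\rel_d(n;V)\to H_{d-1}(n-1;V)$ for the connecting homomorphism.

Let $\cV$ be a family of coefficient systems, with two functions $o,u\colon\cV\to\N$. In the examples $o(V)$ is the first rank in which $V$ is nonzero. The function $u$ keeps track of determinant twists, and is zero in the symplectic cases. Fix an integer $s\ge2$ and integers $\alpha_1,\alpha_2,\ldots$. We impose the following axioms for each $V\in\cV$.

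\begin{enumerate}[(I)]
\item\label{ax:branch} \emph{Branching.} The system $\Sigma V$ has a finite filtration whose graded pieces are of the form $\tau_{\ge o(V)-1}U$, with $U\in\cV$, $o(U)\ge o(V)-2$ and $u(U)\le u(V)$. For infinitely many $m$, all the $\Gamma_m$-modules $\Sigma^aV(m)$ are semisimple.
\item\label{ax:twist} \emph{Twisting.} If $2u(V)>n$ and $V(n)\ne0$, there is $V'\in\cV$ with $V'(n)\cong V(n)$ as $\Gamma_n$-modules and $n-u(V)\le u(V')\le\frac12n$.
\item\label{ax:stable} \emph{Stable vanishing.} If $H_j(\infty;V)\ne0$, then $o(V)\le sj$ and $u(V)\le j$.
\item\label{ax:cells} \emph{Cells.} Let $n>\max(2d+2,2u(V))$, and suppose that
\begin{equation}\label{eq:higher}
H^\rel_{d-b}(n-a;\Sigma^aV)=0\qquad\text{for all }b\ge2\text{ and }1\le a\le\alpha_b.
\end{equation}
\begin{enumerate}[(a)]
\item If $H^\rel_{d-1}(n-a;\Sigma^aV)=0$ for $1\le a\le\alpha_1$, then $H_d^\rel(n;V)=0$.
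\item If $\partial$ vanishes on $H^\rel_{d-1}(n-a;\Sigma^aV)$ for $1\le a\le\alpha_1$, then $\partial$ vanishes on $H^\rel_d(n;V)$.
\end{enumerate}
\end{enumerate}

\begin{thm}\label{thm:general}
Assume Axioms \ref{ax:branch}--\ref{ax:cells}, and let $c\ge2$ be an integer such that
\begin{equation}\label{eq:numerics}
\begin{aligned}
\alpha_1&\le s-1,& 2\alpha_1&\le s+c,\\
\alpha_b&\le s(b-1)+1,\qquad& 2\alpha_b&\le s(b-1)+c+2\qquad(b\ge2).
\end{aligned}
\end{equation}
Let $V\in\cV$ and $n>2u(V)$.
\begin{enumerate}[(i)]
\item If $n>sd+c$, then $H_d^\rel(n;V)=0$.
\item If $n>sd+c+2$, then $H_d(n-1;V)\to H_d(n;V)$ is an isomorphism.
\end{enumerate}
\end{thm}

\subsection{A method for verifying Axiom \ref{ax:cells}}

For a sequence of chain complexes $C(0)\to C(1)\to\cdots$, let $H^\rel_*(n;C)$ be the homology of the cone of $C(n-1)\to C(n)$. It again has a connecting homomorphism $\partial$.

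\begin{lem}\label{lem:method}
Let $C\subset C'\subset C''$ be such sequences. If $H_d^\rel(n;C'')=0$ and $H^\rel_{d+1}(n;C''/C')=0$, then the boundary map $H^\rel_{d+1}(n;C'/C)\to H_d^\rel(n;C)$ is surjective. If moreover $\partial$ vanishes on its source, then $\partial$ vanishes on its target.
\end{lem}

\begin{proof}
The long exact sequence of $(C'',C')$ gives $H^\rel_d(n;C')=0$, and that of $(C',C)$ then gives surjectivity. The boundary maps of $(C',C)$ commute with $\partial$ up to sign.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}

We first note that for $V\in\cV$ the system $\Sigma^aV$ has a finite filtration with graded pieces
\begin{equation}\label{eq:pieces}
\tau_{\ge e}U,\qquad U\in\cV,\quad e\le o(U)+a,\quad u(U)\le u(V).
\end{equation}
This is clear for $a=0$. By Axiom \ref{ax:branch}, the shift of such a piece is filtered by systems $\tau_{\ge e'}U'$ with $u(U')\le u(U)$ and
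\[e'=\max(e,o(U))-1\le o(U)+a-1\le o(U')+a+1,\]
which proves the claim for $a+1$.

We now argue by induction on $d\ge0$. Assume the theorem in all degrees below $d$, for all members of $\cV$.

\subsubsection{Comparison with stable homology}

\begin{lem}\label{lem:compare}
Let $j<d$ and $U\in\cV$. The map $H_j(m;U)\to H_j(\infty;U)$ is surjective if $m\ge sj+c$. It is injective if $m\ge sj+c+2$ and $m>u(U)+j$.
\end{lem}

\begin{proof}
We may suppose $j\ge0$. If $2u(U)\le m$, the inductive hypothesis applies to every stabilisation from rank $m$ onwards, and gives both claims.

Suppose $2u(U)>m$. As $m\ge2j$, we have $u(U)>j$, so the target is zero by Axiom \ref{ax:stable}. For injectivity we may assume $U(m)\ne0$, and take $U'$ as in Axiom \ref{ax:twist}. Then $j<m-u(U)\le u(U')\le\frac12m$. By the first case, $H_j(m;U)\cong H_j(m;U')$ injects into $H_j(\infty;U')$, which is zero by Axiom \ref{ax:stable}.
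\end{proof}

\subsubsection{Shifts}

\begin{lem}\label{lem:shifts}
Let $V\in\cV$, $n>2u(V)$, $0\le j<d$ and $a\ge1$. Put $m=n-a$.
\begin{enumerate}[(1)]
\item If $m\ge sj+c+2$ and $n-2a>sj$, then $H_j^\rel(m;\Sigma^aV)=0$.
\item If $m-1\ge sj+c+2$ and $n-2a\ge2j+2$, then $H_j(m-1;\Sigma^aV)\to H_j(\infty;\Sigma^aV)$ is injective.
\end{enumerate}
\end{lem}

\begin{proof}
(1) It suffices to treat each piece $\tau_{\ge e}U$ of \eqref{eq:pieces}. Since $n-2a\ge2j$, we have $m-j\ge\frac12n>u(U)$. By Lemma \ref{lem:compare}, both $H_j(m;U)$ and $H_{j-1}(m-1;U)$ inject into the stable homology, and $H_j(m-1;U)$ surjects onto it. Thus stabilisation from rank $m-1$ to rank $m$ is surjective in degree $j$ and injective in degree $j-1$. In other words $H_j^\rel(m;U)=0$, which settles the case $e<m$.

If $e>m$ the coefficients vanish. If $e=m$, then
\[H_j^\rel(m;\tau_{\ge m}U)=H_j(m;U)\hookrightarrow H_j(\infty;U).\]
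Here $o(U)\ge e-a=n-2a>sj$, so the last group is zero by Axiom \ref{ax:stable}.

(2) Now $m-1-j\ge\frac12n>u(U)$. For each piece, $H_j(m-1;\tau_{\ge e}U)$ is zero or equals $H_j(m-1;U)$, so it injects into the stable homology by Lemma \ref{lem:compare}. Let $0\to V_1\to V_2\to V_3\to0$ be a step of the filtration. It splits in infinitely many ranks by Axiom \ref{ax:branch}, so $H_j(\infty;V_1)\to H_j(\infty;V_2)$ is injective. Suppose the desired injectivity holds for $V_1$ and $V_3$. A stably trivial class in $H_j(m-1;V_2)$ maps to zero in $H_j(m-1;V_3)$, so it lifts to $H_j(m-1;V_1)$. The lift is stably trivial, hence zero. The claim follows by induction along the filtration.
\end{proof}

\subsubsection{The inductive step}

Let $n\ge sd+c+1$, so that $n>2d+2$. Let $1\le b\le d$ and $1\le a\le\alpha_b$, and put $j=d-b$. Since $s\ge2$, \eqref{eq:numerics} gives $a\le sb-1$ and $2a\le sb+c$. Hence $n-a\ge sj+c+2$ and $n-2a>sj$, and $H^\rel_{d-b}(n-a;\Sigma^aV)=0$ by Lemma \ref{lem:shifts}(1). For $b>d$ this group vanishes trivially. Axiom \ref{ax:cells}(a) now proves (i).

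For (ii), let $n\ge sd+c+3$, so that $n>2(d+1)+2$. Surjectivity follows from (i). For injectivity we show that $\partial$ vanishes on $H^\rel_{d+1}(n;V)$, using Axiom \ref{ax:cells}(b) in degree $d+1$.

Let $2\le b\le d+1$ and $1\le a\le\alpha_b$, and put $j=d+1-b<d$. By \eqref{eq:numerics} we again have $n-a\ge sj+c+2$ and $n-2a>sj$. So Lemma \ref{lem:shifts}(1) verifies \eqref{eq:higher} in degree $d+1$. It remains to see that
\[\partial\colon H_d^\rel(n-a;\Sigma^aV)\longrightarrow H_{d-1}(n-a-1;\Sigma^aV)\]
is zero for $1\le a\le\alpha_1$. This is trivial if $d=0$. Otherwise put $j=d-1$. By \eqref{eq:numerics} we have $n-a-1\ge sj+c+2$ and $n-2a\ge sj+3\ge2j+2$. Lemma \ref{lem:shifts}(2) shows that stabilisation is injective on the target of $\partial$, so $\partial=0$. This completes the proof of Theorem \ref{thm:general}.\qed

\section{The algebraic destabilisation complexes for the Burau representation}\label{sec:burau}

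This section verifies Axiom \ref{ax:cells} for the braid groups and the systems $E_\lambda(n)=V_\lambda(n-1)$, where $E_0$ is the constant system. It is not needed for Theorems \ref{thm:mod} and \ref{thm:aut}.

\subsection{Homology of even and odd symplectic groups}\label{sec:groups}

Let $G_n\subset\GL_n$ be the algebraic group over $\Q$ fixing
\[\omega=\sum_{i<j}e_i^*\wedge e_j^*\qquad\text{and}\qquad\phi=\sum_ie_i^*.\]
We recall some facts from \cite[\S3.1]{MPPRW}. Block sum maps $G_a\times G_b$ into $G_{a+b}$. If $n$ is even, $\omega$ is nondegenerate and $G_n$ is the stabiliser of a nonzero vector in $\Sp_n$. If $n$ is odd, $\omega$ is nondegenerate on $\ker\phi$ and $G_n=\Sp(\ker\phi)$. Thus $G_n=\Sp_{n-1}$; in particular $G_0$ and $G_1$ are trivial, $G_2=\mathbb G_a$, and $G_3=\mathrm{SL}_2$. The Burau representation $\beta_n\to G_n(\Q)$ sends $\sigma_j$ to $\exp(N_j)=1+N_j$, where $N_j$ has the block
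$\left(\begin{smallmatrix}1&1\\-1&-1\end{smallmatrix}\right)$
in rows and columns $j,j+1$ and is zero elsewhere. The reduced representation is $\ker\phi$. (The convention of \cite{MPPRW} differs by the automorphism $\sigma_j\mapsto\sigma_j^{-1}$, which does not affect homology.)

Representations of algebraic groups are rational, that is, unions of finite-dimensional algebraic ones. For a representation $V$ of $G$, let $C(G;V)$ be the normalised chain complex of the simplicial vector space $[p]\mapsto\mathcal O(G^p)^*\otimes V$, and let $H_*(G;V)$ be its homology. For finite-dimensional $V$ this is the linear dual of the Hochschild complex of $V^*$, so $H_j(G;V)=H^j(G;V^*)^*$. The functor $C(G;-)$ is exact and preserves filtered colimits. We write $C(\beta_n;V)$ for the normalised bar complex. Evaluation of functions at points gives a chain map $C(\beta_n;V)\to C(G_n;V)$.

\begin{lem}\label{lem:algebraic}\mbox{}
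\begin{enumerate}[(1)]
\item For $n\le2$, the map $C(\beta_n;V)\to C(G_n;V)$ is a quasi-isomorphism.
\item If $V$ is a representation of $\GL_n$, then $H_j(G_n;V)=0$ for $0<j<n-1$.
\item The cone of $C(G_{n-1};E_\lambda(n-1))\to C(G_n;E_\lambda(n))$ has no homology in degree $d$ if $n>2d+2$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $V$ finite-dimensional. For (1), only $\Z\to\mathbb G_a$ needs comment. By unipotence we reduce to $V=\Q$, where both sides have homology $\Q$ in degrees $0$ and $1$ only, and the map is an isomorphism.

For odd $n$ the group $G_n$ is reductive and has no higher homology. For even $n$ we have $\Sp_n/G_n=\mathbb A^n\smallsetminus0$, and derived induction to the reductive group $\Sp_n$ \cite[I.4.5, I.4.8, I.5.12]{Jan} gives
\[H^j(G_n;V^*)=\big(V^*\otimes H^j(\mathbb A^n\smallsetminus0,\mathcal O)\big)^{\Sp_n}.\]
This vanishes unless $j\in\{0,n-1\}$, proving (2).

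For (3) it suffices to show that, for $j<\frac12n-1$, the group $H_j(G_n;E_\lambda(n))$ vanishes unless $j=0$ and $\lambda=0$. For odd $n$ this holds because $E_\lambda(n)$ is irreducible or zero. For even $n$ the group is the space of $\Sp_{n-2}$-invariants in the $j$th homology of the unipotent radical of $G_n$, which may equally be computed with its Lie algebra or an arithmetic lattice. The required vanishing for $j<n-1-l(\lambda)$ is \cite[Proposition 4.32]{MPPRW}. This suffices, since $E_\lambda(n)=0$ unless $l(\lambda)\le\frac12n$.
\end{proof}

\subsection{The complexes}

Let $V$ be a representation of $G_n$. For $a+b=n$, block sum and the shuffle map give associative products
\[C(\beta_a;C(\beta_b;V))\to C(\beta_n;V),\qquad C(\beta_a;C(G_b;V))\to C(G_n;V).\]
We form the two-sided bar construction
\[\cB_n(V)=\bigoplus_{p\ge0}\ \bigoplus_{\substack{n_0+\dots+n_{p+1}=n\\ n_1,\dots,n_p>0}}C\big(\beta_{n_0};\cdots C(\beta_{n_p};C(G_{n_{p+1}};V))\cdots\big)[p],\]
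whose bar differential is the alternating sum of the maps merging two adjacent blocks. Its augmentation $\cB_n(V)\to C(G_n;V)$ is a quasi-isomorphism, by the usual contraction inserting an empty block on the left.

The terms with $n_0\ge n-a$ form a subcomplex $F_a\cB_n(V)$. Put $P_a=\cB_a/F_{a-1}\cB_a$. This is an exact functor from representations of $G_a$ to nonnegatively graded chain complexes, and it preserves filtered colimits. We have
\begin{equation}\label{eq:graded}
F_0\cB_n(V)=C(\beta_n;V),\qquad F_a\cB_n(V)/F_{a-1}\cB_n(V)\cong P_a\big(C(\beta_{n-a};V)\big),
\end{equation}
where $G_a$ acts through the last $a$ coordinates, and $P_a$ of a complex means the total complex. The $P_a$ play the part of the suspended destabilisation complexes of \cite{MPPRW}.

\begin{thm}\label{thm:conn}
Let $V$ be a representation of $G_a$. The complex $P_a(V)$ is acyclic for $a=1,2$, and $H_p(P_a(V))=0$ for $p<\frac23a$.
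\end{thm}

Before proving this we draw the consequence we need.

\begin{prop}\label{prop:cellsbraid}
The systems $E_\lambda$ satisfy Axiom \ref{ax:cells} with $u=0$ and $\alpha_b=\lfloor\frac32(b+1)\rfloor$.
\end{prop}

\begin{proof}
Let $V=E_\lambda$ and $n>2d+2$, and assume \eqref{eq:higher}. Adding a strand on the left of the first block gives filtered maps $\cB_{n-1}(V(n-1))\to\cB_n(V(n))$, compatible with the augmentations. We apply Lemma \ref{lem:method} to the resulting sequences $F_0\subset F_3\subset\cB$. By Lemma \ref{lem:algebraic}(3), $H_d^\rel(n;\cB)=0$.

By \eqref{eq:graded} and exactness of $P_a$, there is a spectral sequence
\[H_p\big(P_a(H_j^\rel(n-a;\Sigma^aV))\big)\Longrightarrow H^\rel_{p+j}(n;F_a/F_{a-1}).\]
In total degree $d+1$ write $p=b+1$ and $j=d-b$. If $a\ge4$, Theorem \ref{thm:conn} allows a nonzero term only when $b\ge2$ and $a\le\alpha_b$, and those terms vanish by \eqref{eq:higher}. Hence $H^\rel_{d+1}(n;\cB/F_3)=0$.

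By Theorem \ref{thm:conn}, $F_3/F_0\to F_3/F_2$ is a quasi-isomorphism. Since $G_3=\mathrm{SL}_2$, there is a natural isomorphism $P_3(Y)\cong\bigoplus_LP_3(L)\otimes\Hom_{G_3}(L,Y)$, with $L$ running over the irreducible representations. As $P_3(L)$ has no homology below degree $2$, we get
\[H^\rel_{d+1}(n;F_3/F_0)\cong\bigoplus_L\bigoplus_{b\ge1}H_{b+1}(P_3(L))\otimes\Hom_{G_3}\big(L,H^\rel_{d-b}(n-3;\Sigma^3V)\big),\]
with $\partial$ acting on the second factor. The terms with $b\ge2$ vanish by \eqref{eq:higher}. Since $\alpha_1=3$, both parts of the axiom follow from Lemma \ref{lem:method}.
\end{proof}

\subsection{The ring of coinvariants}

Fix $r\ge1$ and let $X=\mathrm{Sym}(\Q^r)$. Then $X^{\otimes n}=\mathrm{Sym}(\Q^n\otimes\Q^r)$ is a polynomial representation of $\GL_n$, and for $r\ge n$ it contains every irreducible one. The Burau representation makes $X$ a braided vector space, with braiding $\sigma$. The ring
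\[R=\bigoplus_{n\ge0}(X^{\otimes n})_{\beta_n}=T(X)/(\operatorname{im}(1-\sigma))\]
is quadratic. We call $n$ the \emph{rank}. Everything is also graded by total polynomial degree, with finite-dimensional bigraded pieces. Duals and dimension counts refer to these pieces.

\begin{prop}\label{prop:koszul}
The map $R_n\to(X^{\otimes n})_{G_n}$ is an isomorphism, and $R$ is Koszul.
\end{prop}

\begin{proof}
Let $V$ be a finite-dimensional polynomial representation of $\GL_n$. A subset $J\subset\{1,\dots,n-1\}$ determines block subgroups $\beta_J=\langle\sigma_j:j\in J\rangle$, $G_J$ and $\GL_J$. Since $\exp(N_j)-1$ acts on $V$ as $N_j$ times a unit, $V_{\beta_J}=V/\sum_{j\in J}N_jV$. The quotient maps between these spaces form a cube, with total complex $\bigoplus_JV_{\beta_J}$. For $V=X^{\otimes n}$ this is the rank $n$ part of the reduced bar complex of $R$, with $J$ in bar degree $n-|J|$. For Koszulness we must show that it has homology only at $J=\varnothing$.

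Let $N_j(t)$ have the block $\left(\begin{smallmatrix}t&t^2\\-1&-t\end{smallmatrix}\right)$ in rows and columns $j,j+1$, and consider the $\Q[t]$-modules
\[V_J=V[t]\Big/\sum_{j\in J}N_j(t)V[t].\]
We have $N_j(t)=t\,DN_jD^{-1}$ for $D=\operatorname{diag}(1,t^{-1},\dots,t^{1-n})$. So after inverting $t$, the cube $(V_J)$ is isomorphic to $(V_{\beta_J}\otimes\Q[t^{\pm1}])$. On the other hand $N_j(0)=-f_j$, where $f_j$ is the $j$th lowering operator of $\mathfrak{gl}_n$. The fibre of $V_J$ at $t=0$ is therefore $V/\sum_{j\in J}f_jV$. Its dimension $\kappa_J$ is the number of irreducible summands of $V$ under $\GL_J$. Semicontinuity gives
\begin{equation}\label{eq:dimensions}
\dim V_{G_J}\le\dim V_{\beta_J}\le\kappa_J.
\end{equation}

Every irreducible polynomial representation of $\GL_m$ has a nonzero $G_m$-invariant functional. Indeed, it embeds in a tensor product of exterior powers of $\Q^m$, with highest weight vector a product of vectors $e_1\wedge\dots\wedge e_i$. The invariant form $\omega^k$ (if $i=2k$) or $\phi\wedge\omega^k$ (if $i=2k+1$) is nonzero on $e_1\wedge\dots\wedge e_i$, by the nondegeneracy recalled in \S\ref{sec:groups}. The tensor product of these forms is the required functional.

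Applying this to each block gives $\dim V_{G_J}\ge\kappa_J$, so equality holds throughout \eqref{eq:dimensions}. This proves the first assertion, and shows that each $V_J$ is free over $\Q[t]$. By semicontinuity of homology, it now suffices to treat the complex $\bigoplus_JV_J$ at $t=0$.

The canonical basis of $V$ has the property that every subspace $f_jV$ is spanned by a subset of it (\cite{Lus}; \cite[Theorems 6 and 7]{Kas}, specialised to $q=1$). So the complex at $t=0$ is a direct sum of complexes indexed by basis vectors $v$. The summand for $v$ is the total complex of the constant cube $\Q$ on the subsets of $\{j:v\notin f_jV\}$. It is acyclic if this set is nonempty, and is concentrated at $J=\varnothing$ otherwise.
\end{proof}

\subsection{The connectivity argument}

Let $\cH$ be the tensor algebra $T(X)$, made into a braided bialgebra using the braiding $-\sigma$ and declaring $X$ primitive. Its dual $B=\cH^*$ is a quantum shuffle algebra, in which the product $X^*\otimes X^*\to B_2$ is $1-\sigma^*$. Let
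\[A=R^!=T(X^*)/(\ker(1-\sigma^*))\]
be the quadratic dual of $R$. Its relations are primitive, so the bialgebra map $T(X^*)\to B$ factors through a bialgebra map $A\to B$. This is injective in ranks $\le2$. Let $\bar A$ be its image, the Nichols algebra. All these spaces are defined by kernels and images of linear combinations of braids. The braiding therefore descends to them, and it preserves the rank of each tensor factor.

\begin{lem}\label{lem:hopf}
The space $\Tor_i^A(B,\Q)$ is concentrated in ranks $\ge3i$.
\end{lem}

\begin{proof}
We first show that $B$ is a free right $\bar A$-module. Write $\bar A^+$ for the augmentation ideal, let $\pi\colon B\to Z=B/B\bar A^+$ be the projection, and choose a graded section $\iota$. The map
\[Z\otimes\bar A\to B,\qquad z\otimes y\mapsto\iota(z)y,\]
is surjective by induction on rank. Put $\psi=(\pi\otimes1)\Delta$. For $y\in\bar A$ we have $\Delta(y)\in1\otimes y+\bar A^+\otimes\bar A$, whence $\psi(xy)=\psi(x)(1\otimes y)$. Thus $\psi(\iota(z)y)$ is $z\otimes y$ plus terms whose first factor has smaller rank than $z$. So the map is also injective.

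Next let $p\colon A\to\bar A$ be the projection. The map $\rho=(1\otimes p)\Delta$ is an algebra homomorphism to the braided tensor product, so $K=\{x\in A:\rho(x)=x\otimes1\}$ is a subalgebra. Applying the counit to the first factor shows that $p(K^+)=0$. Hence $K^+$ lies in ranks $\ge3$.

The first paragraph applies equally to $\bar A^*\subset A^*$, for which the quotient is $K^*$. So $A$ and $K\otimes\bar A$ have the same graded dimension. Choose a graded section $\iota'$ of $p$. For $x\in K$, the element $\rho(x\iota'(y))$ is $x\otimes y$ plus terms whose second factor has smaller rank than $y$. Therefore $x\otimes y\mapsto x\iota'(y)$ is an injection $K\otimes\bar A\to A$, and so a bijection.

It follows that $A$ is a free left $K$-module and $\Q\otimes_KA=\bar A$. Consequently
\[\Tor_i^A(B,\Q)\cong Z\otimes\Tor^A_i(\bar A,\Q)\cong Z\otimes\Tor_i^K(\Q,\Q),\]
and the last factor is a subquotient of $(K^+)^{\otimes i}$.
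\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conn}]
For $a=1,2$, Lemma \ref{lem:algebraic}(1) lets us replace the algebraic group in the last block by a braid group. The resulting complex is contracted by inserting an empty block on the right.

Let $a\ge3$, and first take $V=X^{\otimes a}$. Consider the dg algebra and left dg module
\[\mathbf A=\bigoplus_nC(\beta_n;X^{\otimes n}),\qquad\mathbf D=\bigoplus_nC(G_n;X^{\otimes n}).\]
By construction, $P_a(X^{\otimes a})$ is the rank $a$ part of the bar complex computing $\Q\otimes^{\mathbb L}_{\mathbf A}\mathbf D$.

Place $\cH_i$ in homological degree $i$. The Fox--Neuwirth cells give a free $\Q\beta_n$-resolution $S_n$ of $\Q$, with basis the compositions of $n$, such that $\bigoplus_nS_n\otimes_{\beta_n}X^{\otimes n}$ is the cobar construction $\Omega\cH$ (\cite[\S4]{ETW}; see also \cite{KS}). Under concatenation the $S_n$ are freely generated by the one-part compositions. By acyclicity, a multiplicative comparison map from the $S_n$ to the bar resolutions can thus be chosen one generator at a time. It gives a quasi-isomorphism of dg algebras $\Omega\cH\to\mathbf A$. Hence for a dg $\mathbf A$-module $\mathbf M$, the twisted tensor product $\cH\otimes_\tau\mathbf M$ computes $\Q\otimes_{\mathbf A}^{\mathbb L}\mathbf M$.

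By Proposition \ref{prop:koszul}, $H_0(\mathbf D)=H_0(\mathbf A)=R$. By Lemma \ref{lem:algebraic}(2), the kernel $\mathbf D^+$ of $\mathbf D\to R$ has homology in rank $n$ only in degrees $\ge n-1$. Filtering by the rank of the first factor shows the same for $\cH\otimes_\tau\mathbf D^+$. As $a-1\ge\frac23a$, it remains to treat $\cH\otimes_\tau R$.

In rank $a$ and degree $p$ this complex is $\cH_p\otimes R_{a-p}$. The differential splits off a factor $X$ on the right using the coproduct of $\cH$, and multiplies it into $R$. Its dual is therefore $B\otimes_A(A\otimes R^*)$, where $A\otimes R^*$ is the Koszul complex of $A$. Since $R$ is Koszul so is $A$, and this Koszul complex resolves $\Q$. We obtain
\[\big(H_p(\cH\otimes_\tau R)_a\big)^*\cong\Tor^A_{a-p}(B,\Q)_a.\]
By Lemma \ref{lem:hopf} this vanishes unless $a\ge3(a-p)$, that is, unless $p\ge\frac23a$.

Taking $r\ge a$, we have proved the theorem for all polynomial representations of $\GL_a$. Now let $V$ be any finite-dimensional representation of $G_a$. As $G_a$ is the stabiliser of a vector in a representation of $\GL_a$, it is an observable subgroup, so $V^*$ embeds in a finite-dimensional representation of $\GL_a$ \cite{BHM}. Dualising, and twisting by a power of the determinant (which is trivial on $G_a$), gives an exact sequence $0\to V'\to\widetilde V\to V\to0$ with $\widetilde V$ polynomial. The sequence
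\[H_p(P_a(\widetilde V))\to H_p(P_a(V))\to H_{p-1}(P_a(V'))\]
then proves the theorem for all such $V$, by induction on $p$. The general case follows by taking filtered colimits.
\end{proof}

\section{Verification of the axioms}\label{sec:verify}

We apply Theorem \ref{thm:general} with the following data, where $M_\lambda(n)=V_\lambda(2n)$. In each case $\alpha_b=\lfloor\frac32(b+1)\rfloor$ for $b\ge2$.
\[
\begin{array}{c|c|c|c|c|c|c}
\Gamma_n&\cV&o&u&s&\alpha_1&c\\\hline
\Mod_n^1&M_\lambda&l(\lambda)&0&3&2&4\\
\Aut(F_n)&W_{\lambda\mu}&l(\lambda)+l(\mu)&\max(l(\lambda),\mu_2')&3&2&4\\
\beta_n&E_\lambda&2l(\lambda)&0&4&3&2
\end{array}
\]
The inequalities \eqref{eq:numerics} follow from $\alpha_2=4$, and from $2\alpha_b\le3b+3$ for $b\ge3$.

\subsection{Branching and twisting}

Write $\lambda\searrow\nu$ if $\lambda_1\ge\nu_1\ge\lambda_2\ge\nu_2\ge\cdots$. Then $\nu\subseteq\lambda$ and $l(\nu)\ge l(\lambda)-1$. By \cite[Corollaries 4.17, 4.19 and 4.22]{MPPRW}, in each case $\Sigma V$ has a finite filtration with graded pieces $\tau_{\ge o(V)-1}U$, where
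\begin{itemize}
\item for $V=E_\lambda$, we have $U=E_\nu$ with $\lambda\searrow\nu$;
\item for $V=M_\lambda$, we have $U=M_\nu$ with $\lambda\searrow\kappa\searrow\nu$ for some $\kappa$;
\item for $V=W_{\lambda\mu}$, we have $U=W_{\nu\xi}$ with $\lambda\searrow\nu$ and $\mu\searrow\xi$.
\end{itemize}
The modules $\Sigma^aV(m)$ are semisimple for all $m$ in the last two cases, being algebraic representations of $\Sp_{2m}(\Z)$ or $\GL_m(\Z)$. For braid groups they are semisimple for odd $m$, as the image of $\beta_m$ has finite index in $\Sp_{m-1}(\Z)$ \cite{AC}. This proves Axiom \ref{ax:branch}.

Axiom \ref{ax:twist} has content only for $\Aut(F_n)$. If $W_{\lambda\mu}(n)\ne0$ has highest weight $w=(w_1\ge\dots\ge w_n)$, then $u(W_{\lambda\mu})$ equals
\[u(w):=\max\big(\#\{i:w_i\ge1\},\ \#\{i:w_i\le-2\}\big).\]
Twisting by $\det^{2k}$ replaces $w$ by the weight $w'$ with $w_i'=w_i+2k$. Choose $k$ so that $w'_{\lceil n/2\rceil}\in\{0,-1\}$. Then $u(w')\le\frac12n$, which proves the existence statement in Theorem \ref{thm:aut}. If $2u(w)>n$, then $k\ne0$. For $k>0$, every index satisfies $w_i\le-2$ or $w_i'\ge1$. For $k<0$, every index satisfies $w_i\ge1$ or $w'_i\le-2$. Either way $u(w)+u(w')\ge n$, as required.

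\subsection{The stable homology}

We turn to Axiom \ref{ax:stable}. Each system has homological stability \cite{MPPRW}, so its stable Betti numbers may be computed in any sufficiently large rank.

\subsubsection{Mapping class groups}
The following consequence of \cite{Loo,Kaw} is well known.

\begin{lem}\label{lem:stablemod}
If $H_j(\infty;M_\lambda)\ne0$, then $|\lambda|\le3j$.
\end{lem}

\begin{proof}
By \cite{Kaw}, the stable cohomology of $\Mod_g^1$ with coefficients in $(\Q^{2g})^{\otimes p}$ is free over the stable cohomology with trivial coefficients. A basis is indexed by the set partitions of $\{1,\dots,p\}$ with a weight $w\ge0$ on each block, singletons having positive weight. A block of size $q$ contributes $q+2w-2$ to the degree.

For large $g$, the tensor power is the direct sum, over partial matchings of $\{1,\dots,p\}$, of the traceless tensors on the unmatched indices. The basis decomposes in the same way according to its blocks with $(q,w)=(2,0)$. By induction on $p$, the Poincar\'e series for traceless tensors is obtained by omitting all partitions having such a block. Every other block satisfies $q\le3(q+2w-2)$. So the traceless tensors have no stable cohomology in degrees below $p/3$. Finally, $M_\lambda(g)$ is a self-dual summand of them for $p=|\lambda|$.
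\end{proof}

\subsubsection{Automorphism groups of free groups}

\begin{lem}\label{lem:stableaut}
If $H_j(\infty;W_{\lambda\mu})\ne0$, then $|\lambda|\le j$ and $|\mu|\le2j$. In particular $o(W_{\lambda\mu})\le3j$ and $u(W_{\lambda\mu})\le j$.
\end{lem}

\begin{proof}
By \cite[Theorem A]{Lin}, the stable cohomology of $\Aut(F_n)$ with coefficients in $W^{\otimes p}\otimes(W^*)^{\otimes q}$ is concentrated in degree $p-q$. Its dimension is the number of set partitions of $\{1,\dots,p\}$ in which $q$ distinct blocks carry the labels $1,\dots,q$. As in Lemma \ref{lem:stablemod}, we decompose by partial matchings, now between the $p$ and the $q$ indices. This shows that the traceless tensors account for the partitions with no labelled singleton. Those exist only if $p\ge2q$, which with $j=p-q$ gives $q\le j$ and $p\le2j$.

Now $H_j(n;W_{\lambda\mu})$ is dual to the cohomology with coefficients in $W_{\mu\lambda}(n)$, so $p=|\mu|$ and $q=|\lambda|$. For the last assertion use $2\mu_2'\le|\mu|$.
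\end{proof}

\subsubsection{Braid groups}
We extract the bound we need from the generating series of \cite{BDPW}.

\begin{lem}\label{lem:stablebraid}
If $H_j(\infty;E_\lambda)\ne0$, then $l(\lambda)\le2j$.
\end{lem}

\begin{proof}
We use symmetric functions in $x_1,x_2,\dots$, with Schur functions $s_\lambda$, complete symmetric functions $h_i$, and the plethystic $\Exp$ and $\Log$. Let $E=E_{(1)}$. The main topological theorem of \cite[\S1.1]{BDPW} states that
\[\sum_{j,\lambda}\dim H_j(\infty;S^\lambda E)(-z)^js_{\lambda'}=\Exp\Big(z^{-1}\Log\big(z+\sum_{i\ge0}h_{2i}z^i\big)-1\Big).\]
By Littlewood's stable branching rule, replacing $S^\lambda E$ by $E_\lambda$ divides the left side by $\Exp(h_2)$. The coefficient of $z$ in the logarithm is $1+h_2$. Writing $\ell_j$ for the coefficient of $z^{j+1}$, we get
\begin{equation}\label{eq:series}
\sum_{j,\lambda}\dim H_j(\infty;E_\lambda)(-z)^js_{\lambda'}=\Exp\Big(\sum_{j\ge1}\ell_jz^j\Big).
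\end{equation}

We claim that $\ell_j$ has degree at most $2j$ in $x_1$, for $j\ge1$. Its homogeneous components have even degree at most $2j+2$, so only the top one matters. That component is the degree $2j+2$ part of $\Log(\sum_ih_{2i})$. The ideal $I=(x_2,x_3,\dots)^2$ is stable under the Adams operations, and
\[\sum_{i\ge0}h_{2i}\equiv\frac{1+x_1(x_2+x_3+\cdots)}{1-x_1^2}\equiv\prod_{i\le k}\frac1{1-x_ix_k}=\Exp(h_2)\pmod I.\]
Hence $\Log(\sum_ih_{2i})\equiv h_2$ modulo $I$. So the top component of $\ell_j$ lies in $I$, proving the claim.

It follows that the coefficient of $z^j$ in \eqref{eq:series} has degree at most $2j$ in $x_1$. Up to sign it is a nonnegative combination of the $s_{\lambda'}$, and $s_{\lambda'}$ has degree $l(\lambda)$ in $x_1$.
\end{proof}

\subsection{The cells}

For braid groups, Axiom \ref{ax:cells} is Proposition \ref{prop:cellsbraid}. For the other families it follows from the cell structures of \cite{MPPRW}.

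\begin{prop}\label{prop:cellsother}
For $\Mod_n^1$ and $\Aut(F_n)$, Axiom \ref{ax:cells} holds with $\alpha_1=2$ and $\alpha_b=\lfloor\frac32(b+1)\rfloor$ for $b\ge2$.
\end{prop}

\begin{proof}
Let $\mathsf Q=\coprod_nQ_n$, where $Q_n$ is $\Sp_{2n}(\Z)$ or $\GL_n(\Z)$. Let $\overline{\mathbf R}$ be the algebra of chains on the kernels of $\Gamma_n\to Q_n$, with its map to the constant functor $\underline\Q_{\mathsf Q}$, as in \cite[\S2.1.3]{MPPRW}. By Proposition 2.11 and Lemmas 4.1 and 4.2 of \cite{MPPRW} (whose proofs check the hypotheses of that proposition), the module homology $H^{\overline{\mathbf R}}_{a,k}(\underline\Q_{\mathsf Q})$ vanishes for $a\ge1$ and $k<\max(\frac23a,\frac12a+1)$. As in \cite[\S2.3.4]{MPPRW}, the approximation theorem \cite[Theorem 11.21]{GKRW} gives a relative CW $\overline{\mathbf R}$-module $\overline{\mathbf R}\to\mathbf M\simeq\underline\Q_{\mathsf Q}$ whose relative cells have rank $a$ and dimension $b+1$, with $b\ge1$ and $1\le a\le\alpha_b$. Let $\mathbf M'$ be its relative $2$-skeleton.

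For $V\in\cV$, the construction of \cite[\S\S2.3.2--2.3.3]{MPPRW} sends an $\overline{\mathbf R}$-module $\mathbf N$ to the sequence of complexes $C_*(Q_n;\mathbf N(n)\otimes V(n))$, with natural stabilisation maps, and it preserves cofibre sequences. It takes $\overline{\mathbf R}$ to chains on $\Gamma_n$, and $\mathbf M$ to chains on $Q_n$, both with coefficients in $V(n)$. It takes the free module on a cell of rank $a$ and dimension $b+1$ to $C_*(\Gamma_{n-a};\Sigma^aV(n-a))[b+1]$; see the proof of \cite[Proposition 2.13]{MPPRW}. Let $C\subset C'\subset C''$ be the sequences obtained from $\overline{\mathbf R}\subset\mathbf M'\subset\mathbf M$.

Let $n>\max(2d+2,2u(V))$. Then
\[H^\rel_d(n;C'')=H_d(Q_n,Q_{n-1};V(n),V(n-1))=0\]
by Borel's theorem, in the form of \cite[Theorems 4.38 and 4.42]{MPPRW}. Indeed, those give vanishing when $d<n-1$ and $n>\frac12o(V)$, provided in the linear case that $n>1+\max(\lambda_2',\mu_2')$. The last condition holds because $\max(\lambda_2',\mu_2')\le u(V)<\frac12n$ and $n\ge3$. If $n\le\frac12o(V)$, the coefficients are zero.

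Hypothesis \eqref{eq:higher} and the skeletal filtration give $H_{d+1}^\rel(n;C''/C')=0$. Finally, $H^\rel_{d+1}(n;C'/C)$ is a direct sum of groups $H_{d-1}^\rel(n-a;\Sigma^aV)$ with $a\in\{1,2\}$, compatibly with $\partial$. Now apply Lemma \ref{lem:method}.
\end{proof}

\subsection{The stable ranges}

\begin{proof}[Proof of Theorems \ref{thm:mod}, \ref{thm:aut} and \ref{thm:braid}]
All four axioms hold for the data in the table. Part (i) of Theorem \ref{thm:general} gives the vanishing of relative homology for $n>3d+4$ in the first two cases, and for $n>4d+2$ in the third. If $n\ge2u(V)$ and $n\ge sd+c+2$, part (ii) applies to every stabilisation from rank $n$ onwards. This gives the isomorphisms with stable homology for $n\ge3d+6$ and $n\ge4d+4$ respectively.
\end{proof}

\begin{rem}\label{rem:twist}
In \cite{MPPRW} the determinant twist is normalised by $\max(\lambda_2',\mu_2')\le\frac12n$. That condition alone does not permit a slope above $\frac14$. Let $d\ge5$ and $n=4d-1$. Then
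\[W_{(1^d),(1^{2d})}(n)\otimes{\det}^2=W_{\lambda,0}(n),\qquad\lambda=(3^d,2^{d-1},1^{2d}),\]
and $\lambda_2'<\frac12n$. By Theorem \ref{thm:aut}, the $d$th homology of $\Aut(F_n)$ with these coefficients surjects onto $H_d(\infty;W_{(1^d),(1^{2d})})\ne0$. But $H_d(\infty;W_{\lambda,0})=0$ by Lemma \ref{lem:stableaut}.
\end{rem}

\end{document}
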